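\documentclass[a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\mon}{\Delta_{\mathrm{mon}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{obs}{Observation}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}
\title{Reducing the order of the exponent in bounds\\ on the diameter of a polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quasi-polynomial bounds of Kalai and Kleitman (1992), Todd (2014), Sukegawa (2017, 2019), and Liu, Ge, and Ye (2026) on the diameter of a $d$-dimensional polyhedron with $n$ facets all have a logarithmic exponent.
We prove the bound $(n-d)^{O(\sqrt{\log d})}$.
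In terms of $n$ alone, this lowers $2^{O(\log^2 n)}$ to $2^{O(\log^{3/2} n)}$.
The bound also holds for shortest monotone paths to an optimal vertex and for connected layer families.

\medskip\noindent
{\bf Keywords:} diameter; polyhedra; monotone path; random sampling
\end{abstract}

\section{Introduction}

All polyhedra in this paper have at least one vertex.
The vertices and bounded edges of such a polyhedron form a connected graph.
We write $\Delta(d,n)$ for the largest diameter of this graph among polyhedra of dimension $d$ with $n$ facets.

The simplex algorithm walks in this graph along edges that improve the objective.
We therefore also consider $\mon(d,n)$, the least $k$ with the following property.
For every such polyhedron, every linear function bounded above on it, and every starting vertex, some path of at most $k$ edges reaches an optimal vertex while strictly increasing the function.

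The bound $\Delta(d,n)\le n-d$ proposed by Hirsch fails for unbounded polyhedra~\cite{KW} and for polytopes~\cite{Sa}.
According to Chen and Wiebe~\cite{CW}, OpenAI has recently reported polytopes whose diameter grows faster than every fixed power of $n$.
We have not examined that construction, and none of our proofs depends on it.

In the other direction, Kalai and Kleitman~\cite{KK} obtained the bound $n^{2+\log_2 d}$ from the inequality
\begin{equation}\label{eq:KK}
\Delta(d,n)\le \Delta(d-1,n-1)+2\Delta(d,\lfloor n/2\rfloor)+2 .
\end{equation}
Later improvements came from sharper analyses of~\eqref{eq:KK}.
Todd~\cite{To} reached $(n-d)^{\log_2 d}$.
Sukegawa~\cite{Su17} lowered Todd's exponent by $1$ for $d\ge7$, by $2$ for $d\ge37$, and by $3-O(1/d)$ in general, and subsequently lowered it to $\log_2 O(d/\log d)$~\cite{Su19}.
To our knowledge, the best general bounds at present are those of Liu, Ge, and Ye~\cite{LGY}:
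\begin{equation}\label{eq:LGY}
\Delta(d,n)\le (n-d)^{\log_2\left((4\ln2+o(1))\,d/(\ln d)^2\right)},
\qquad
\Delta(d,n)\le (n-d)^{\frac12\log_2(n-d)+O(1)} .
\end{equation}
For $n=2d$, every one of these bounds is $2^{\Theta(\log^2 d)}$.

\subsection{Main results}

We replace the logarithm in the exponent by its square root.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for all $d\ge2$ and $n\ge d+2$, both $\Delta(d,n)$ and $\mon(d,n)$ are at most each of
\begin{description}\setlength{\itemsep}{0pt}
\item[$(a)$] $(n-d)^{C\sqrt{\log_2 d}}$,
\item[$(b)$] $(n-d)^{C\sqrt{\log_2 (n-d)}}$,
\item[$(c)$] $(n-d)^{C\sqrt{\log_2\left(2+d/\log_2(n-d)\right)}}$.
\end{description}
\end{thm}

\noindent
Once $d$ exceeds an absolute constant, Bound $(a)$ improves the bounds of~\cite{Su17,Su19} and the first bound in~\eqref{eq:LGY}, for all $n\ge d+2$ simultaneously.
Bound $(b)$ improves the second bound in~\eqref{eq:LGY} for large $n-d$.
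Bound $(c)$ refines $(a)$ when there are many facets, and is polynomial when $n$ is exponential in $d$.

\subsection{Our approach}

The proof of~\eqref{eq:KK} can be read as follows.
Given a ball in the graph that misses the optimum, it finds a smaller such ball, inside some face, that touches at most half as many facets.
The radius drops by a factor of order $d$.
We show that for a loss of $d^{O(1)}$ in the radius, the number of facets can be divided by $2^s$, where $s\approx\sqrt{\log_2 d}$.
We work with lists of facets and alternate two operations.
\begin{description}\setlength{\itemsep}{0pt}
\item[$(i)$] \emph{Splitting} finds two balls and divides a list into two parts, one for each ball. A vertex of either ball lies on very few facets of the corresponding part, apart from those defining the current face. We pass to one of the balls at random. The radius drops only by a factor $2^{O(s)}$.
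\item[$(ii)$] \emph{Sampling} replaces the part corresponding to the chosen ball by a random sample that is $2^s$ times shorter.
\end{description}
The initial list has length $d\,2^{O(s)}$, so about $s$ replacements exhaust it.
One splitting serves many lists at once, so the other part gets a new chance in the next stage.
After $6s$ stages, all but a fraction $2^{-s}$ of the facets have been eliminated.

Splitting adapts the argument of Kalai and Kleitman, in Kalai's version for monotone paths~\cite{Ka} (see also~\cite[Section~3.3]{Zi}), from single facets to large sets of facets.
The analysis of sampling uses the sample compression argument of Littlestone and Warmuth; see~\cite{FW}.
Random sampling of constraints is familiar in linear programming from the work of Clarkson~\cite{Cl}.

\subsection{Related work}

In fixed dimension the diameter is at most linear in $n$.
Larman~\cite{La} proved the bound $2^{d-3}n$ for polytopes, and it extends to polyhedra~\cite{LMS}.
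Gallagher and Kim~\cite{GK} iterated~\eqref{eq:KK} to a binomial bound with an exponent of order $\log(2+d/\log n)$, which should be compared with Bound $(c)$.
These results remain preferable when $n$ is exponential in $d$.

Eisenbrand, H\"ahnle, Razborov, and Rothvo\ss~\cite{EHRR} extended the arguments of Kalai and Kleitman and of Larman to connected layer families.
Benedetti and Menara~\cite{BM} recently sharpened the resulting bounds for such families and for normal simplicial complexes.
Our bounds hold in these settings too; see Remark~\ref{rem:clf}.

\section{Preliminaries}

We use only one property of a linear program: on each face, a locally optimal vertex is optimal.
This is in the spirit of the abstract objective functions discussed in~\cite{Ka}.

Let $V$ be a set of $n$ elements, let $G$ be a nonempty graph whose nodes are distinct $d$-subsets of $V$, and let $c$ be a real function on the nodes.
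For $S\subseteq V$, let $G_S$ be the subgraph induced by the nodes containing $S$.
If $G_S$ is nonempty, $\opt(S)$ denotes the maximum of $c$ on it, and the nodes attaining this maximum are \emph{optimal in $G_S$}.
We call $(V,G,c)$ a \emph{$(d,n)$-program} if the following holds for every $S$.
\begin{description}
\item[$(P)$] Every node of $G_S$ that is not optimal in $G_S$ has a neighbor in $G_S$ with a larger value of $c$.
\end{description}
A path is \emph{increasing} if $c$ strictly increases along it.
Let $H(d,n)$ be the least $k$ such that, in every $(d,n)$-program, every node has an increasing path of at most $k$ edges to an optimal node of $G$.

\begin{prop}\label{prop:reduce}
$\Delta(d,n)\le\mon(d,n)\le H(d,n)$.
\end{prop}

\begin{proof}
Every vertex of a polyhedron is the unique maximizer of some linear function, which gives the first inequality.

For the second, let $Q\subseteq\bbR^d$ be a $d$-dimensional polyhedron with set of facets $V$, and let $c$ be a linear function bounded above on $Q$.
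Take as nodes the sets of $d$ facets that have linearly independent normals and contain a common vertex.
A node determines its vertex, and we give it the value of $c$ at that vertex.
Join two nodes if their vertices are adjacent in $Q$.
The normals of the facets through a vertex span $\bbR^d$, so every set of these facets with independent normals extends to a node at that vertex.

Suppose that a node of $G_S$ is not optimal in $G_S$.
Then its vertex does not maximize $c$ on the face cut out by $S$, so it has an improving edge in that face.
This edge is bounded because $c$ is bounded above, and its other end carries a node containing $S$.
Thus $(P)$ holds.
An increasing path to an optimal node of $G$ gives an increasing path of the same length to an optimal vertex of $Q$.
\end{proof}

\subsection{Basic idea of our proof}

Fix a $(d,n)$-program.
Consider a triple $w=(S,u,\ell)$, where $u$ is a node of $G_S$ and $\ell$ is a positive integer.
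Its \emph{ball} $B(w)$ is the set of nodes reached from $u$ by increasing paths in $G_S$ with at most $\ell-1$ edges.
We call $w$ a \emph{window} if no node of $B(w)$ is optimal in $G_S$.
The \emph{base} of $w$ is $S$, its \emph{length} is $\ell$, and its \emph{link} is
\[
\lk(w)=\{v\in V\setminus S:\ v\text{ belongs to some node of }B(w)\}.
\]
For windows $w$ and $w'$ with bases $S$ and $S'$, write $w'\preceq w$ if $S'\supseteq S$ and $B(w')\subseteq B(w)$.
This relation is transitive.

\begin{obs}\label{obs:link}
The link of a window is nonempty, and $w'\preceq w$ implies $\lk(w')\subseteq\lk(w)$.
\end{obs}

\begin{proof}
If $w=(S,u,\ell)$ is a window, then $G_S$ has at least two nodes.
Hence $|S|<d$ and $\emptyset\ne u\setminus S\subseteq\lk(w)$.
The second assertion is immediate.
\end{proof}

The next lemma takes the place of~\eqref{eq:KK}.
It is proved in Section~\ref{sec:method}.

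\begin{lem}\label{lem:key}
Let $s$ be a positive integer, and let $w$ be a window with base $S$ whose length $\ell$ is divisible by $2^{360s^2}$.
Then there is a window $w'\preceq w$, with base $S'$ and length $\ell/2^{360s^2}$, such that
\[
|S'|=|S|+2^{s^2}
\qquad\text{or}\qquad
|\lk(w')|\le 2^{-s}\,|\lk(w)| .
\]
\end{lem}

Neither alternative can occur often, which gives the following bound.

\begin{prop}\label{prop:iterate}
Let $n>d\ge1$ and $d^*=\min\{d,n-d\}$.
For every positive integer $s$,
\[
H(d,n)\le 2^{360s^2q},
\qquad\text{where}\quad
q=\left\lfloor\frac{d^*}{2^{s^2}}\right\rfloor+\left\lfloor\frac{1+\log_2(n-d)}{s}\right\rfloor+1 .
\]
\end{prop}

\begin{proof}
Let $u$ be any node, let $z$ be an optimal node of $G$, and put $S=u\cap z$.
Then $d-|S|=|z\setminus u|\le d^*$ and $n-|S|\le2(n-d)$.
Every optimal node of $G_S$ is optimal in $G$.
It therefore suffices to show that $(S,u,2^{360s^2q})$ is not a window.

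If it were, we could apply Lemma~\ref{lem:key} $q$ times in succession.
Bases never shrink and have at most $d$ elements, so the first alternative occurs at most $\lfloor d^*/2^{s^2}\rfloor$ times.
The first link has at most $2(n-d)$ elements.
By Observation~\ref{obs:link}, the second alternative thus occurs at most $\lfloor(1+\log_2(n-d))/s\rfloor$ times.
These numbers add up to $q-1$, a contradiction.
\end{proof}

\section{Proof Method}\label{sec:method}

Fix $s$ and a window $w_0$ as in Lemma~\ref{lem:key}, with base $S_0$.
Put
\[
j=6s,\qquad R=2^{26s},\qquad T=2^jR^2=2^{58s},\qquad N_k=2^{s(s-k+25)}\quad(0\le k\le s).
\]
Let $w\preceq w_0$ have base $S$.
A set $F\subseteq V\setminus S$ is \emph{visible} from $w$ if some node of $B(w)$ contains $F$ and
\[
|S\cup F|\le|S_0|+2^{s^2}.
\]
We shall enlarge bases only by visible sets, so every base below has at most $|S_0|+2^{s^2}$ elements.
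The definitions give the following at once.

\begin{obs}\label{obs:visible}
A subset of a visible set is visible.
If $w'\preceq w$ have bases $S'$ and $S$, and $F$ is visible from $w'$, then $(S'\setminus S)\cup F$ is visible from $w$, and hence so is $F$.
\end{obs}

A \emph{list} $X$ of length $N$ is a sequence of $N$ entries, each of which is an element of $V$ or a blank.
Repetitions are allowed.
Let $V(X)$ be the set of elements of $V$ that occur in $X$.
For $A\subseteq V$, let $\mu_X(A)$ be the number of positions whose entry lies in $A$, divided by $N$.
Note that
\begin{equation}\label{eq:size}
|A|\le N\mu_X(A)\qquad\text{for }A\subseteq V(X).
\end{equation}
The list $X|A$ is obtained from $X$ by turning all entries outside $A$ into blanks, so it has the same length as $X$.
A \emph{sample} from a list $Y$ is a list whose entries are read from independent, uniformly random positions of $Y$.

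The first procedure is deterministic.
All ties and free choices in it are resolved by linear orders, fixed once and for all, on the nodes, on the subsets of $V$, and on the pairs $(\sigma,F)$ of a binary string and a subset of $V$.
We abbreviate $\mu_{X_\sigma}$ to $\mu_\sigma$.

\begin{description}\setlength{\itemsep}{0pt}
\item[{\rm\textsc{Split}}]
\item[\emph{Input:}] a window $w\preceq w_0$ of length $2^{60s}\eta$, where $\eta$ is an integer, and at most $2^j$ lists $X_\sigma$ indexed by binary strings
\item[\emph{Output:}] windows $w^0,w^1$ and, for each $\sigma$, a partition $V(X_\sigma)=A^0_\sigma\cup A^1_\sigma$
\item[{\rm Step 0:}] Let the current window be $w$.
\item[{\rm Step 1:}] Let $(S,u,\ell)$ be the current window and put $w^0=(S,u,\eta)$.
Call $(\sigma,F)$ a \emph{candidate} if $F\subseteq V(X_\sigma)$ is visible from $w^0$ and $\mu_\sigma(F)>R^{-2}$.
If there is no candidate, put $w^1=w^0$ and go to Step~4.
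Otherwise \emph{select} a candidate $(\sigma,F)$ that maximizes $\opt(S\cup F)$, and take a node $y\in B(w^0)$ containing $F$.
\item[{\rm Step 2:}] If $(S\cup F,y,\ell-2\eta)$ is a window, make it the current window and return to Step~1.
\item[{\rm Step 3:}] Otherwise take a node $z\in B(S\cup F,y,\ell-2\eta)$ that is optimal in $G_{S\cup F}$, and a neighbor $z'$ of $z$ in $G_S$ with $c(z')>c(z)$.
Put $w^1=(S,z',\eta)$.
\item[{\rm Step 4:}] For each $\sigma$, greedily choose a maximal family of pairwise disjoint sets $F_1,F_2,\ldots\subseteq V(X_\sigma)$, each visible from $w^0$ and with $\mu_\sigma(F_h)>1/R$.
Let $A^1_\sigma$ be their union, and let $A^0_\sigma=V(X_\sigma)\setminus A^1_\sigma$.
\end{description}
Each execution of Step~1 begins a new \emph{trial}.

\begin{lem}\label{lem:split}
\textsc{Split} is well defined and makes at most $T$ trials.
Its outputs $w^0,w^1\preceq w$ are windows of length $\eta$.
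Moreover:
\begin{description}\setlength{\itemsep}{0pt}
\item[$(i)$] for $\beta\in\{0,1\}$, every $F\subseteq A^\beta_\sigma$ that is visible from $w^\beta$ satisfies $\mu_\sigma(F)\le1/R$;
\item[$(ii)$] the selected sets are pairwise disjoint, and their union is visible from $w$.
\end{description}
\end{lem}

\begin{proof}
A selected set is disjoint from the current base, which contains all sets selected earlier.
Since $\mu_\sigma(V)\le1$, each index $\sigma$ is selected fewer than $R^2$ times.
Hence there are fewer than $T$ selections and at most $T$ trials.
As $2^{60s}\ge4T$, every trial has $\ell\ge4T\eta-2(T-1)\eta>2\eta$.

Consider one trial, and measure distances from $u$ along increasing paths in $G_S$.
Clearly $w^0$ is a window and $w^0\preceq(S,u,\ell)$.
The node $y$ is at distance at most $\eta-1$.
Every node of $B(S\cup F,y,\ell-2\eta)$ is therefore at distance at most $\ell-\eta-2$, and lies in $B(S,u,\ell)$.
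So Step~2 can only pass to a window that is $\preceq$ the current one.
In Step~3 we have $z\in B(S,u,\ell)$, so $z$ is not optimal in $G_S$, and $z'$ exists by $(P)$.
The nodes of $B(w^1)$ are at distance at most $(\ell-\eta-2)+1+(\eta-1)<\ell$.
Thus $w^1$ is a window and $w^1\preceq(S,u,\ell)$.

Observation~\ref{obs:visible}, applied to the last selected set if there is one, now gives $(ii)$.

For $(i)$, we first note that the output windows have the following property:
\begin{equation}\label{eq:both}
\mu_\sigma(F')\le R^{-2}\quad\text{whenever $F'\subseteq V(X_\sigma)$ is visible from both $w^0$ and $w^1$.}
\end{equation}
Otherwise $(\sigma,F')$ is a candidate in the last trial, so that trial selects some set $F$ and executes Step~3.
Every node of $B(w^1)$ then has value at least $c(z')>\opt(S\cup F)\ge\opt(S\cup F')$.
No such node contains $S\cup F'$, a contradiction.

For $\beta=0$, assertion $(i)$ is the maximality in Step~4.
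For $\beta=1$, there are fewer than $R$ sets $F_h$, and each $F\cap F_h$ is visible from both windows.
By~\eqref{eq:both}, $\mu_\sigma(F)=\sum_h\mu_\sigma(F\cap F_h)\le1/R$.
\end{proof}

The second procedure is randomized.
Let $k(\sigma)$ be the number of ones in a binary string $\sigma$, and let $\Sigma_i$ be the set of binary strings of length $i$ with $k(\sigma)\le s$.
The empty string is denoted by $\varnothing$.

\begin{description}\setlength{\itemsep}{0pt}
\item[{\rm\textsc{SplitAndSample}}]
\item[\emph{Input:}] the window $w_0$
\item[\emph{Output:}] a window $w_j$
\item[{\rm Stage 0:}] Let $X_\varnothing$ be a sample of length $N_0$ from a list that enumerates $\lk(w_0)$ without blanks or repetitions.
\item[{\rm Stage $i$ ($i=1,\dots,j$):}] Run \textsc{Split} on $w_{i-1}$ and the lists $X_\sigma$, $\sigma\in\Sigma_{i-1}$.
Toss one fair coin $\beta\in\{0,1\}$ and put $w_i=w^\beta$.
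For each $\sigma\in\Sigma_{i-1}$, put
\[
X_{\sigma0}=X_\sigma|A_\sigma^{1-\beta},\qquad Y_\sigma=X_\sigma|A_\sigma^{\beta}.
\]
If $k(\sigma)<s$, let $X_{\sigma1}$ be a sample of length $N_{k(\sigma)+1}$ from $Y_\sigma$.
\end{description}

The lists $X_\sigma$ and $Y_\sigma$ always have length $N_{k(\sigma)}$.
We may therefore draw all coins and all sampling positions independently before the run starts.
By Lemma~\ref{lem:split}, we have $w_j\preceq\dots\preceq w_0$, and the length of $w_j$ is that of $w_0$ divided by $2^{60sj}=2^{360s^2}$.

\subsection{Correctness: proof of Lemma~\ref{lem:key}}

Let $\Lambda$ be the random set of all $v$ such that $\{v\}$ is visible from $w_j$.
Thus $\Lambda\subseteq\lk(w_0)$.
Either the base of $w_j$ has exactly $|S_0|+2^{s^2}$ elements, or it has fewer and $\Lambda=\lk(w_j)$.
Lemma~\ref{lem:key} therefore follows once we prove
\begin{equation}\label{eq:goal}
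\bbE\,|\Lambda|\le2^{-s}\,|\lk(w_0)| .
\end{equation}

The main difficulty is that $\Lambda$ depends on the samples, so a sample need not give an unbiased estimate of its size.
We show that each sample influences $\Lambda$ through only a few of its entries, and then apply the following compression bound.
Its proof is in Appendix~\ref{app:sampling}.

\begin{lem}\label{lem:sampling}
Let $X$ be a sample of length $N$ from a fixed list $Y$, and let $0<\delta\le1$ with $\delta N$ an integer.
Let $L$ be a finite nonempty set of labels, and let $\Phi$ be a fixed map from subsets of $V\times L$ to subsets of $V$.
If a random set $\pi$ always satisfies $\pi\subseteq V(X)\times L$ and $|\pi|\le\delta N$, then
\[
\bbE\bigl[\mu_Y(\Phi(\pi))-\mu_X(\Phi(\pi))\bigr]\le\delta+\sqrt{\frac\delta2\,\ln\frac{e|L|}{\delta}} .
\]
\end{lem}

The samples drawn by the procedure are the lists $X_\tau$ with $\tau$ empty or ending in~$1$.
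In the next two claims, $X_\tau$ is such a sample, drawn in Stage~$i$ from the list $Y$, and $N$ is its length.

\begin{clm}\label{clm:small}
Every subset of $V(Y)$ that is visible from $w_i$ has at most $2^{-25s}N$ elements.
\end{clm}

\begin{proof}
If $\tau=\varnothing$, a set visible from $w_0$ has at most $2^{s^2}=2^{-25s}N_0$ elements by definition.
Otherwise $\tau=\sigma1$ and $Y=Y_\sigma$.
Lemma~\ref{lem:split}$(i)$ and~\eqref{eq:size} then give the bound $N_{k(\sigma)}/R=2^{-25s}N_{k(\sigma)+1}$.
\end{proof}

\begin{clm}\label{clm:transfer}
With $\varepsilon=2^{-7s-1}$, we have $\bbE\,\mu_Y(\Lambda)\le\bbE\,\mu_\tau(\Lambda)+\varepsilon$.
\end{clm}

\begin{proof}
Condition on all coins, and on all sampling positions except those used to draw $X_\tau$.
This fixes $w_i$, $Y$, and the lists $X_\sigma$ with $\sigma\in\Sigma_i\setminus\{\tau\}$, while $X_\tau$ is still a sample from $Y$.
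Call a string of length at least $i$ \emph{inner} if it begins with $\tau$, and \emph{outer} otherwise.
We use the same words for the corresponding lists and candidates.
Let $L=\{1,\dots,j\}\times\{1,\dots,T\}$, and define the \emph{transcript}
\[
\pi=\bigl\{(v,(h,t)):\ h>i,\ \text{trial $t$ of Stage $h$ selects an inner candidate $(\sigma,F)$ with $v\in F$}\bigr\}.
\]

\emph{The transcript is short.}
Every element of an inner list belongs to $V(X_\tau)\subseteq V(Y)$, so $\pi\subseteq V(X_\tau)\times L$.
By Lemma~\ref{lem:split}$(ii)$, the sets selected in a Stage $h>i$ are disjoint, and their union is visible from $w_{h-1}$, hence from $w_i$.
By Claim~\ref{clm:small}, the inner ones among them contain at most $2^{-25s}N$ elements in total.
Since $j\le2^{3s}$, we obtain $|\pi|\le\delta N$ with $\delta=2^{-22s}$.
Note that $\delta N$ is an integer.

\emph{The transcript determines $\Lambda$.}
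Consider two runs that obey the conditioning and have the same transcript.
We show by induction that, from the end of Stage~$i$ on, they have the same current window and the same outer lists.
Suppose this holds at the start of trial $t$ of Stage $h$.
Then the two runs have the same outer candidates.
\begin{itemize}\setlength{\itemsep}{0pt}
\item If the label $(h,t)$ occurs in $\pi$, both runs select the set of elements carrying this label.
\item If it does not occur, neither run selects an inner candidate, because selected sets are nonempty. If an outer candidate exists, both runs select the best one, with ties broken by the fixed order. If none exists, neither run has any candidate.
\end{itemize}
The outcome of Steps 1--3 is determined by the current window and the selected set, or the absence of one.
So both runs begin the next trial with the same window, or both enter Step~4 with the same $w^0$ and $w^1$.
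In Step~4, the partition of an outer list depends only on that list and on $w^0$.
The coin and the outer sampling positions are fixed.
Hence $w_h$ and the new outer lists agree, which completes the induction.
In particular, the two runs have the same $w_j$ and the same $\Lambda$.

Thus $\Lambda=\Phi(\pi)$ for a map $\Phi$ that is fixed under the conditioning, and Lemma~\ref{lem:sampling} applies.
We have $|L|\le2^{61s}$, so $e|L|/\delta\le2^{85s}$ and $\ln(e|L|/\delta)\le64s$.
Using $32s\le2^{5s}$, the error in Lemma~\ref{lem:sampling} is at most
\[
2^{-22s}+\sqrt{32s}\;2^{-11s}\le2^{-22s}+2^{-8.5s}\le\left(2^{-15}+2^{-1.5}\right)2^{-7s}\le\varepsilon .
\]
Averaging over the conditioning proves the claim.
\end{proof}

\begin{clm}\label{clm:mass}
$\sum_{\sigma\in\Sigma_j}\bbE\,\mu_\sigma(V)\le2^{-s-1}$.
\end{clm}

\begin{proof}
We have $\mu_\varnothing(V)=1$.
The coin of a stage is independent of the partitions found in that stage, so $\mu_{\sigma0}(V)$ and $\mu_{Y_\sigma}(V)$ both have expectation $\frac12\bbE\,\mu_\sigma(V)$.
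Sampling preserves this expectation.
Hence $\bbE\,\mu_\sigma(V)=2^{-i}$ for $\sigma\in\Sigma_i$, and the sum equals
\[
2^{-j}|\Sigma_j|\le2^{-j}\sum_{\sigma\in\{0,1\}^j}4^{s-k(\sigma)}=4^s\left(\frac58\right)^{6s}\le4^{-s}\le2^{-s-1},
\]
where we used $(5/8)^6<1/16$.
\end{proof}

We now prove~\eqref{eq:goal}.
Let $1\le i\le j$ and $\sigma\in\Sigma_{i-1}$.
By construction,
\[
\mu_\sigma(\Lambda)=\mu_{\sigma0}(\Lambda)+\mu_{Y_\sigma}(\Lambda).
\]
If $k(\sigma)<s$, Claim~\ref{clm:transfer} bounds the expectation of the last term by $\bbE\,\mu_{\sigma1}(\Lambda)+\varepsilon$.
If $k(\sigma)=s$, the last term is zero.
Indeed, for $v\in\Lambda\cap V(Y_\sigma)$ the set $\{v\}$ would be visible from $w_i$ with $\mu_\sigma(\{v\})\ge1/N_s>1/R$, contrary to Lemma~\ref{lem:split}$(i)$.

Writing $M_i=\sum_{\sigma\in\Sigma_i}\bbE\,\mu_\sigma(\Lambda)$, we conclude that $M_{i-1}\le M_i+2^{i-1}\varepsilon$.
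Together with Claim~\ref{clm:transfer} for $\tau=\varnothing$ and Claim~\ref{clm:mass}, this gives
\[
\frac{\bbE\,|\Lambda|}{|\lk(w_0)|}\le M_0+\varepsilon\le M_j+2^j\varepsilon\le2^{-s-1}+2^{6s}\,2^{-7s-1}=2^{-s}.
\]
This proves~\eqref{eq:goal}, and with it Lemma~\ref{lem:key}.\qed

\section{Choice of the Parameter}

It remains to choose $s$ in Proposition~\ref{prop:iterate}.
Let $d\ge2$ and $n\ge d+2$, and put
\[
\lambda=\log_2(n-d),\qquad \xi=\log_2\left(2+\frac{d^*}{\lambda}\right).
\]
Since $\lambda\ge1$, and $2+a\le a^2$ for $a\ge2$, we have
\begin{equation}\label{eq:xi}
1\le\xi\le\min\left\{2\log_2d,\ \ 2\lambda,\ \ \log_2\left(2+d/\lambda\right)\right\}.
\end{equation}

\begin{obs}\label{obs:final}
$H(d,n)\le(n-d)^{9720\sqrt\xi}$.
\end{obs}

\begin{proof}
Take $s=\lceil\sqrt\xi\,\rceil+1$.
By~\eqref{eq:xi}, $s\le3\sqrt\xi\le6\lambda$.
Moreover,
\[
2^{s^2}=2^{(s-1)^2}\,2^{2s-1}\ge2^\xi s\ge sd^*/\lambda .
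\]
The number $q$ of Proposition~\ref{prop:iterate} is therefore at most $\lambda/s+2\lambda/s+1$, and
\[
360s^2q\le360s(3\lambda+s)\le360\cdot3\sqrt\xi\cdot9\lambda=9720\,\lambda\sqrt\xi .\qedhere
\]
\end{proof}

Proposition~\ref{prop:reduce}, Observation~\ref{obs:final}, and the three upper bounds in~\eqref{eq:xi} give Bounds $(a)$, $(b)$, and $(c)$ with $C=14000$.
This completes the proof of Theorem~\ref{thm:main}.

\begin{rem}\label{rem:clf}
A \emph{connected layer family}~\cite{EHRR} is a sequence $\mathcal L_0,\dots,\mathcal L_h$ of disjoint nonempty families of $d$-subsets of an $n$-set such that, for every $S$, the indices of the layers with a member containing $S$ are consecutive.
Join all pairs of sets in consecutive layers, and let $c$ be the index of the layer.
This is a $(d,n)$-program, so $h\le H(d,n)$, and $h$ obeys the three bounds of Theorem~\ref{thm:main}.
The same holds for the dual diameter of a pure normal $(d-1)$-dimensional simplicial complex on $n$ vertices, because the distance layers around a facet form a connected layer family.
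\end{rem}

\begin{rem}
We have not tried to optimize $C$, and the improvement is asymptotic.
In dimensions of practical size, the explicit bounds of~\cite{To,Su17} remain smaller.
The proof also shows only that short monotone paths exist; it does not supply an efficient pivot rule.
\end{rem}

\begin{rem}
We do not determine the true order of $\Delta(d,n)$.
By Theorem~\ref{thm:main}, the ratio $\log\Delta(d,n)/\log n$ is $O(\sqrt{\log d})$, and the construction reported in~\cite{CW} would make it unbounded.
In our proof, dividing the link by $2^s$ takes $\Theta(s)$ stages, each costing a factor $2^{\Theta(s)}$, and this is the source of the square root.
We do not know whether the order $\sqrt{\log d}$ can be lowered, even for $H(d,n)$.
\end{rem}

\appendix
\section{Proof of Lemma~\ref{lem:sampling}}\label{app:sampling}

Write $X=(x_1,\dots,x_N)$ and $r=\delta N$.
Let $\mathcal P$ be the family of subsets of $\{1,\dots,N\}\times L$ with at most $r$ elements.
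The usual estimate for a sum of binomial coefficients gives $|\mathcal P|\le(eN|L|/r)^r=(e|L|/\delta)^r$.

For $P\in\mathcal P$, let $I_P$ be the set of positions that occur in $P$, and define
\[
\Lambda_P=\Phi\bigl(\{(x_a,l):(a,l)\in P,\ x_a\in V\}\bigr),
\qquad
D_P=\sum_{a\notin I_P}\bigl(\mu_Y(\Lambda_P)-\mathbf 1[x_a\in\Lambda_P]\bigr).
\]
Given the entries $x_a$ with $a\in I_P$, the set $\Lambda_P$ is fixed.
The terms of $D_P$ are then independent, have mean zero, and each lies in an interval of length one.
Hoeffding's lemma~\cite{Ho} states that such a term $Z$ satisfies $\bbE\,e^{\theta Z}\le e^{\theta^2/8}$ for all $\theta>0$.
Hence $\bbE\,e^{\theta D_P}\le e^{\theta^2N/8}$, and Jensen's inequality gives
\[
\bbE\max_{P}D_P\le\frac1\theta\ln\sum_{P}\bbE\,e^{\theta D_P}\le\frac r\theta\ln\frac{e|L|}{\delta}+\frac{\theta N}8 .
\]
The minimum of the right-hand side over $\theta>0$ is $N\sqrt{(\delta/2)\ln(e|L|/\delta)}$.

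In every outcome, $\Phi(\pi)=\Lambda_P$ for some $P\in\mathcal P$.
For this $P$,
\[
N\bigl(\mu_Y(\Lambda_P)-\mu_X(\Lambda_P)\bigr)\le D_P+|I_P|\le\max_{P'}D_{P'}+\delta N .
\]
Taking expectations and dividing by $N$ proves the lemma.\qed

\end{document}
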